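\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
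\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mst}{M^\ast_{\mathrm{HYM}}}
\newcommand{\Mbar}{\overline M_{\mathrm{HYM}}}
\newcommand{\Mmu}{\overline M^{\mu}}
\newcommand{\MGM}{\overline M^{\mathrm{GM}}}
\newcommand{\Mss}{M^{\mu ss}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\dd}{^{\vee\vee}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Quot}{Quot}

\begin{document}

\title[Theta polynomials and the HYM compactification]{Theta polynomials and the compactified moduli space of Hermitian-Yang-Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
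\keywords{Hermitian-Yang-Mills connections, Donaldson-Uhlenbeck compactification, theta functions, Chow forms}
\subjclass[2020]{14D20, 14J60, 32G13, 53C07}

\begin{abstract}
Greb, Sibley, Toma and Wentworth proved that the gauge theoretic compactification of the moduli space of Hermitian-Yang-Mills connections on a projective manifold is a complex space, and a finite quotient of the compactification by slope semistable sheaves. We give a short proof of their theorem. By evaluating theta functions on all complete intersection curves of a fixed multidegree at once, we attach one polynomial to each slope semistable sheaf. It is the product of the polynomial of the associated polystable reflexive sheaf and a power of the Chow form of the associated cycle, and it determines both. Its coefficients identify the gauge theoretic compactification with a closed subvariety of a projective space. As a by-product the complex structure is projective, which answers a question of the same authors.
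\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective manifold of dimension $n$ and $(E,h)\to X$ a hermitian vector bundle of rank $r$, with a fixed integrable unitary connection on $\det E$. The Donaldson-Uhlenbeck-Yau theorem \cite{Don87,UY} gives an identification
\[
\Phi: M^s\lra \Mst
\]
between the moduli space of slope stable holomorphic structures on $E$ and that of irreducible Hermitian-Yang-Mills (HYM) connections, the determinant being fixed on both sides. This space is in general not compact. Algebraic geometry and gauge theory complete it in different ways, and our subject is the relation between the results.

\subsection{Three compactifications}
On the algebraic side there are the closure $\MGM$ of $M^s$ in the Gieseker-Maruyama moduli space, and the closure $\Mmu$ of the weak normalisation $(M^s)^{wn}$ in the moduli space of slope semistable sheaves of Greb and Toma \cite{GT}. On the analytic side, by work of Uhlenbeck, Tian, and Bando-Siu, a sequence of HYM connections subconverges to an \emph{ideal connection}. This is a pair $(\cE,\cC)$ formed by a polystable reflexive sheaf and an effective cycle of codimension two. The set of all such limits is the gauge theoretic compactification $\Mbar$.

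A slope semistable sheaf $\cF$ also determines a pair of this kind, namely
\[
\gamma(\cF)=\bigl((\Gr\cF)\dd,\ \cC_{(\Gr\cF)\dd/\Gr\cF}\bigr),
\]
where $\Gr\cF$ is a Jordan-H\"older graded object and $\cC_\cT$ denotes the codimension two cycle of a sheaf $\cT$.

\subsection{A complex structure on the HYM compactification}
We prove the following two theorems. Apart from projectivity, they are the main results of Greb, Sibley, Toma and Wentworth \cite[Thms.\ 1.1, 1.2 and Cor.\ 1.3]{GSTW}, which extend Jun Li's theorem for surfaces \cite{Li}.

\begin{thm}[{\sc Compactness}]\label{thm:I}
The space $\Mbar$ is compact and metrisable, and $\Mst$ is open and dense in it.
\end{thm}

\begin{thm}[{\sc Projective structure}]\label{thm:II}
The rule $[\cF]\mapsto\gamma(\cF)$ defines a continuous surjection $\overline\Phi:\Mmu\to\Mbar$. Call a function on an open subset of $\Mbar$ holomorphic if its composition with $\overline\Phi$ is holomorphic. Then:
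\begin{enumerate}
\item $\Mbar$ is a reduced complex space, and is the analytification of a projective variety.
\item There are natural surjective morphisms
\[
(\MGM)^{wn}\lra\Mmu\stackrel{\overline\Phi}{\lra}\Mbar ,
\]
of which the first is birational and the second is finite.
\item $\overline\Phi$ extends $\Phi^{wn}$, and $(\Mst)^{wn}\to\Mbar$ is an isomorphism onto a dense Zariski open subset.
\end{enumerate}
\end{thm}

The complex structure is the one considered in \cite[Sect.\ 5.1]{GSTW}. There it is shown to come from an algebraic space, and whether it is projective, or even a scheme, is left open \cite[Sect.\ 1.6]{GSTW}. We are not aware of an earlier answer.

\subsection{The method}
Let $f=(f_1,\dots,f_{n-1})$ be the equations of a complete intersection curve $C_f$, and let $\phi$ be a matrix of forms defining a theta function for bundles on curves. The value of this theta function on $\cF|_{C_f}$ is a determinant. We do not fix the curve, but regard the determinant as a polynomial $\theta_\cF(f,\phi)$ on an affine space. If $\gamma(\cF)=(\cE,\cC)$, then up to a constant
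\begin{equation}\label{eq:key}
\theta_\cF=\theta_\cE\cdot R_\cC^{\,\kappa},
\end{equation}
where $R_\cC(f)$ is the Chow form of $\cC$ and $\kappa>0$ is fixed. It follows that $\theta_\cF$ and $\gamma(\cF)$ determine one another. So a single morphism from $\Mmu$ to a projective space has exactly the fibres of $\overline\Phi$.

Gauge theory enters through one statement: a limit of \emph{smooth} HYM connections is $\gamma$ of a limit in the Quot scheme. We obtain the multiplicities in it by computing the degree of a map $S^3\to\GL_N$ in two ways. Compactness and continuity then follow from a general extension argument.

Several parts of the proof in \cite{GSTW} thereby become unnecessary. On the analytic side these are the compactness theory for sequences of singular connections, with its $\bar\partial$-estimates on annuli, and the singular Bott-Chern formula. On the algebraic side they are the restriction of families along flags, the reduction to Li's theorem, and the theorems of Cartan and Artin. No result of \cite{GSTW} is used. Besides the construction of the moduli spaces and textbook material, we rely on Theorems \ref{thm:langer}, \ref{thm:ACK}, \ref{thm:BS} and \ref{thm:tian} below. The sequential compactness of the larger space of all ideal connections, an intermediate result of \cite{GSTW}, is neither needed nor proved here.

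\subsection{Earlier work}
The use of theta functions on curves in this problem goes back to Donaldson \cite{Don90}, Le Potier \cite{LP} and Li \cite{Li}, and in higher dimensions to \cite{GT}. Pavel and Tajakka \cite{PT} use derived restriction to produce sections of determinant line bundles. Letting the curve move, so that bubbling shows up as a common factor, is the quasi-map point of view of Braverman-Finkelberg-Gaitsgory \cite{BFG}; see also Baranovsky \cite{Bar}. The Chow form as the determinant of a Koszul complex is due to Cayley; see \cite{KM}.

The construction of a limiting sheaf from orthonormal bases in Section \ref{sec:sheaf} follows \cite{Li} and \cite[Sect.\ 4.2]{GSTW}. It is standard that a bubbling multiplicity is the degree of a gauge transformation; see \cite[Sect.\ 3.2]{GSTW}, and \cite{CS} for a related comparison of multiplicities. Lemma \ref{lem:degree} is the simplest case of a theorem of Atiyah and Hirzebruch \cite{AH}. Chen and Wentworth \cite{CW} extend the results of \cite{GSTW} to multipolarisations along the original lines. Zhou \cite{Zhou} recently realised Uhlenbeck limits on K\"ahler surfaces as flat limits, using convergent local resolutions like those in Section \ref{sec:cycle}. The contribution of the present paper is the identity \eqref{eq:key} in this setting and the proof built on it.

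\subsection{Organisation and conventions}
Sections \ref{sec:background} and \ref{sec:gauge} contain the definitions and the results we quote. Section \ref{sec:comparison} compares analytic and algebraic limits. Section \ref{sec:theta}, which is purely algebraic, constructs the theta polynomial. The theorems are proved in Section \ref{sec:complex}.

We fix a very ample line bundle $\cO(1)$ on $X$ and a K\"ahler form $\omega$ whose class is proportional to $c_1(\cO(1))$. We assume $n\ge2$, the case of curves being classical. Varieties are reduced but may be reducible. Unless stated otherwise, (semi)stable means torsion free and slope (semi)stable. The sign $\doteq$ denotes equality up to a nonzero constant factor.

\section{Semistable sheaves and their moduli}\label{sec:background}

\subsection{Jordan-H\"older filtrations}
Let $\cJ$ be the holomorphic line bundle given by the fixed connection on $\det E$, and let $\tau$ be the Hilbert polynomial of $E$. A semistable sheaf $\cF$ has a filtration $\cF_\bullet$ whose quotients $\cG_j=\cF_j/\cF_{j-1}$ are stable of the same slope, and $\Gr\cF=\bigoplus\cG_j$. For a sheaf $\cT$ supported in codimension at least two, $\cC_\cT$ is the sum of the irreducible subvarieties of codimension two, each weighted by the length of $\cT$ at its generic point. Up to isomorphism, $\gamma(\cF)$ is independent of the filtration. This is proved in \cite[Appendix]{BTT}, and for the sheaves we consider it also follows from the proof of Proposition \ref{prop:theta}.

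The semistable sheaves with Hilbert polynomial $\tau$ form a bounded family \cite[Thm.\ 3.3.7]{HL}. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, so do their quotients $\cF/\cF_j$. Hence the set $\cB$ of all the sheaves $\cF_j$, $\cG_j$ and $\cG_j\dd$ that arise from them is bounded.

\subsection{Compactifications by sheaves}\label{sec:GT}
Choose $m$ such that all semistable sheaves with Hilbert polynomial $\tau$ are $m$-regular, and put $V=\C^{\tau(m)}$ and $\cH=V\otimes\cO(-m)$. Consider the locus in $\Quot(\cH,\tau)$ of quotients $\cH\to\cF$ that induce an isomorphism $V\to H^0(\cF(m))$, with $\cF$ semistable, of determinant $\cJ$, and with the Chern classes of $E$. Let $\cZ$ be its weak normalisation, which is homeomorphic to it, and let $\mathscr U$ be the universal sheaf on $X\times\cZ$. Taking determinants of cohomology gives a homomorphism $\lambda(w)=\det p_{\cZ!}(\mathscr U\otimes w)$ from $K(X)$ to $\SL(V)$-linearised line bundles on $\cZ$. With $\eta=1-[\cO(-1)]$ and a point $x_0\in X$, set
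\[
u=-r\eta^{n-1}+\chi(E\cdot\eta^{n-1})[\cO_{x_0}],\qquad \mathscr L=\lambda(u).
\]

We recall the construction of Greb and Toma \cite[Sects.\ 4 and 5]{GT}. For a suitable $N>0$,
\[
\Mss=\operatorname{Proj}\bigoplus\nolimits_{k\ge0}H^0(\cZ,\mathscr L^{Nk})^{\SL(V)}
\]
is a projective variety with an ample line bundle $\cO_{\Mss}(1)$. There is a surjective invariant morphism $\pi:\cZ\to\Mss$, written $\cF\mapsto[\cF]$, and invariant sections of $\mathscr L^{Nk}$ descend to sections of $\cO_{\Mss}(k)$. The space $(M^s)^{wn}$ is Zariski open in $\Mss$, and $\Mmu$ is its closure. Finally, the weak normalisation of the Gieseker-Maruyama space has a natural morphism to $\Mss$ that is the identity on $(M^s)^{wn}$. Since $M^s$ is dense in both compactifications, this gives the first map of Theorem \ref{thm:II}(2), and shows that it is surjective and birational. As usual, $\Mst$ carries the complex structure transported from $M^s$ by $\Phi$.

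\subsection{Restriction and theta functions}

\begin{thm}[{Langer \cite[Thm.\ 5.2]{Lan}}]\label{thm:langer}
Let $\cG$ be a stable sheaf on a polarised projective manifold $(Y,H)$ with $\dim Y\ge2$. If $D\in|dH|$ is smooth and $\cG|_D$ is torsion free, then $\cG|_D$ is stable, provided that $d$ exceeds a bound depending only on $\rank\cG$, on $H^{\dim Y}$, and on the discriminant $\Delta(\cG)\cdot H^{\dim Y-2}$.
\end{thm}

\begin{thm}[{\'Alvarez-C\'onsul and King \cite[Thm.\ 7.10]{ACK}}]\label{thm:ACK}
Fix a Hilbert polynomial $P$. For every sufficiently large $a$ there are $b>a$ and $s,t>0$ with $sP(a)=tP(b)$ and the following property. For a pure Gieseker semistable sheaf $\cW$ on $X$ with Hilbert polynomial $P$, consider the polynomial
\[
\vartheta_\cW(\phi)=\det\bigl(\phi:H^0(\cW(a))^{\oplus s}\to H^0(\cW(b))^{\oplus t}\bigr),\qquad
\phi\in\Hom\bigl(\cO(a)^{\oplus s},\cO(b)^{\oplus t}\bigr),
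\]
which is defined up to a constant. Then $\vartheta_\cW\ne0$, and $\vartheta_\cW\doteq\vartheta_{\cW'}$ only if $\cW$ and $\cW'$ are S-equivalent.
\end{thm}

Indeed, the theorem cited says that the values at finitely many $\phi$ embed the moduli space in a projective space. We apply it only to semistable vector bundles on smooth curves in $X$.

\section{The gauge theoretic compactification}\label{sec:gauge}

\subsection{Ideal connections}
A unitary connection $A$ is HYM if it is integrable and $\sqrt{-1}\Lambda F_A=\mu\,\mathbf I$ for a constant $\mu$. We write $\ch_2(A)=-\frac1{8\pi^2}\tr(F_A\wedge F_A)$.

\begin{thm}[{Bando and Siu \cite{BS}}]\label{thm:BS}
Let $A$ be a HYM connection with $L^2$ curvature on a hermitian bundle over the complement of a closed subset of $X$ of finite Hausdorff $(2n-4)$-measure. The holomorphic bundle of $A$ extends uniquely to a reflexive sheaf $\cE$ on $X$. This sheaf is polystable, and the metric and connection extend smoothly to $X\setminus\sing\cE$. Every polystable reflexive sheaf arises in this way from a connection that is unique up to unitary isomorphism.
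\end{thm}

An \emph{ideal connection} is an isomorphism class of pairs $x=(\cE,\cC)$, where $\cE$ is polystable and reflexive of rank $r$ and determinant $\cJ$, and $\cC$ is an effective cycle of codimension two. We denote by $A_x$ the connection of Theorem \ref{thm:BS}, and we set
\[
S(x)=\sing\cE\cup|\cC|,\qquad c(x)=\ch_2(A_x)-\cC .
\]
Thus $S(x)$ is a subvariety of codimension at least two and $c(x)$ is a current. Points of $\Mst$ are ideal connections with $S(x)=\emptyset$. Below, compact sets $K$ are smoothly bounded domains.

\begin{defi}\label{def:conv}
We write $x_i\to x$ if
\begin{enumerate}
\item $c(x_i)\to c(x)$ weakly, and
\item every compact $K\subset X\setminus S(x)$ is disjoint from $S(x_i)$ for large $i$, and there are bundle isometries $g_i$ over $K$ with $g_i^*A_{x_i}\to A_x$ in $C^\infty(K)$.
\end{enumerate}
The space $\Mbar$ is the set of limits of sequences in $\Mst$. A subset is closed if it contains the limits in $\Mbar$ of its sequences.
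\end{defi}

By a diagonal argument, the $g_i$ can be taken to be defined on an exhaustion of $X\setminus S(x)$. We shall use the usual consequence of the formula $dg=g\,(g^*A)-A\,g$:
\begin{equation}\label{eq:boot}
\text{if $A_i$ and $g_i^*A_i$ are bounded in $C^j(K)$, the isometries $g_i$ are bounded in $C^{j+1}(K)$.}
\end{equation}

\subsection{Uhlenbeck limits}

\begin{thm}[{Uhlenbeck, Nakajima \cite{Nak}, Tian \cite[Sect.\ 3.1 and Thm.\ 4.3.3]{Tian}}]\label{thm:tian}
There are constants $\varepsilon_0,\sigma_0>0$ such that any sequence of HYM connections on $(E,h)$ has a subsequence $A_i$ with the following properties.
\begin{enumerate}
\item The set $\Sigma$ of points $p$ with $\liminf_i\sigma^{4-2n}\int_{B_\sigma(p)}|F_{A_i}|^2\ge\varepsilon_0$ for all $\sigma\le\sigma_0$ is closed and has finite Hausdorff $(2n-4)$-measure.
\item Up to isometries, $A_i$ converges smoothly on compact subsets of $X\setminus\Sigma$ to a HYM connection $A$ with $L^2$ curvature.
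\item $\ch_2(A_i)\to\ch_2(A)-\cC$ weakly, for an effective cycle $\cC$ of codimension two.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:limits}
Limits in the sense of Definition \ref{def:conv} are unique, and every sequence in $\Mst$ has a convergent subsequence. If $A_i\in\Mst$ converges to $x$ and $|F_{A_i}|$ is uniformly bounded on an open set, then this set is disjoint from $S(x)$.
\end{lemma}

\begin{proof}
Suppose that $x_i\to x$ and $x_i\to y$. By \eqref{eq:boot}, the isometries comparing the two gauges subconverge off $S(x)\cup S(y)$ to one that identifies $A_x$ with $A_y$. The reflexive sheaves are therefore isomorphic, and $c(x)=c(y)$ shows that the cycles agree.

Now take $A_i$, $\Sigma$, $A$ and $\cC$ as in Theorem \ref{thm:tian}, let $\cE$ be the reflexive extension of $A$, and put $S=\sing\cE\cup|\cC|$. Smooth convergence off $\Sigma$ gives $S\subset\Sigma$. Every HYM connection with constant $\mu$ satisfies
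\begin{equation}\label{eq:energy}
|F_A|^2\,d\mathrm{vol}=r\mu^2\,d\mathrm{vol}-8\pi^2\ch_2(A)\wedge\frac{\omega^{n-2}}{(n-2)!}.
\end{equation}
So the measures $|F_{A_i}|^2d\mathrm{vol}$ converge weakly, and off $S$ their limit is the smooth measure $|F_A|^2d\mathrm{vol}$. Hence $\Sigma=S$. The $\det g_i$ are unit sections whose covariant derivatives tend to zero, so they subconverge to a parallel isomorphism $\det\cE\cong\cJ$ off $S$, which extends across $S$. Thus $x=(\cE,\cC)$ is an ideal connection and $A_i\to x$. The last assertion follows from $S(x)=\Sigma$ and uniqueness.
\end{proof}

\begin{rem}\label{rem:compare}
These definitions agree with those of \cite[Sects.\ 3.3 and 3.5]{GSTW}. One reading is forced: the convergence of currents, stated there in the mass norm, must be understood weakly as in Tian's theorem, since smooth forms cannot converge in mass to a current with a nonzero cycle part. The further conditions imposed there hold automatically, for the following reasons.

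(a) For $x\in\Mbar$ we have $[c(x)]=\ch_2(E)$. The bundle of $A_x$ is isometric to $E$ off $S(x)$, because $X\setminus S(x)$ deformation retracts onto a compact subset. The isometries can be made compatible with determinants by dividing by an $r$-th root of the almost constant discrepancy. The proof of $\Sigma=S$ also shows that $S(x)$ is the union of $|\cC|$ and the set where $|F_{A_x}|^2$ has nonzero $(2n-4)$-density.

(b) If $(\cE_i,\cC_i)\to(\cE,\cC)$, then by \eqref{eq:energy} the positive measures $|F_{A_{x_i}}|^2d\mathrm{vol}+8\pi^2\cC_i\wedge\omega^{n-2}/(n-2)!$ converge to the corresponding measure for $x$. So the $\cC_i$ have bounded degree, and comparing singular parts shows that each of their limits is a subcycle of $\cC$.
\end{rem}

\section{Comparison of analytic and algebraic limits}\label{sec:comparison}

The goal of this section is the following.

\begin{prop}\label{prop:limit}
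Suppose that $A_i\in\Mst$ converges to $x=(\cE,\cC)$, and let $\cE_i=(E,\bar\partial_{A_i})$. After passing to a subsequence, there are points $q_i:\cH\to\cE_i$ of $\cZ$ that converge in $\cZ$ to a point $q:\cH\to\cF$ with $\gamma(\cF)=x$.
\end{prop}

\subsection{The limiting sheaf}\label{sec:sheaf}
For $k\ge m$ choose an $L^2$-orthonormal basis of $H^0(\cE_i(k))$; it has $\tau(k)$ elements. The HYM equation and the Bochner formula give $\Delta|e|^2\ge-c_k|e|^2$ for holomorphic sections $e$. So the mean value inequality bounds the basis elements in $L^\infty$, uniformly in $i$. By elliptic estimates and a diagonal argument we may assume that, for every $k$, their images under $g_i^{-1}$ converge in $C^\infty_{loc}(X\setminus S(x))$. The limits are holomorphic, and they extend to sections of $\cE(k)$ by reflexivity. By dominated convergence they are orthonormal. They therefore span a subspace $V_k\subset H^0(\cE(k))$ of dimension $\tau(k)$.

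Multiplication by a section of $\cO(1)$ is given in these bases by a matrix of $L^2$ products, and these products converge as well. Hence $\bigoplus_{k\ge m}V_k$ is a graded submodule of $\bigoplus_k H^0(\cE(k))$. It defines a subsheaf $\cF\subset\cE$ with $V_k\subset H^0(\cF(k))$ and with Hilbert polynomial $\tau$. In particular $\cF$ has the same rank and degree as $\cE$. So $\cT=\cE/\cF$ is supported in codimension at least two, and $\cF$ is semistable with determinant $\cJ$. It is then $m$-regular, so $V_k=H^0(\cF(k))$ for all $k\ge m$.

The bases for $k=m$ now define quotients $q_i:\cH\to\cE_i$ and $q:\cH\to\cF$, with $g_i^{-1}q_i\to q$ off $S(x)$. For each $k\ge m$, the matrices of the surjections $H^0(\cH(k))\to H^0(\cE_i(k))$ converge to that of the surjection $H^0(\cH(k))\to H^0(\cF(k))$. For large $k$ these surjections define Grothendieck's embedding of $\Quot(\cH,\tau)$ in a Grassmannian. Hence $q_i\to q$. Chern classes are locally constant in flat families, so $q\in\cZ$.

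Write $\cE$ as a sum of stable sheaves, and intersect $\cF$ with the partial sums. This is a Jordan-H\"older filtration of $\cF$. Its quotients are subsheaves of the summands, and their cokernels are the quotients of a filtration of $\cT$. Therefore $\gamma(\cF)=(\cE,\cC_\cT)$, and it remains to show that $\cC_\cT=\cC$.

\subsection{The limiting cycle}\label{sec:cycle}
For a map $g$ to $\GL_N$ put $\beta(g)=\frac1{24\pi^2}\tr(g^{-1}dg)^3$. If $g$ is defined on $S^3$, put $\deg g=\int_{S^3}\beta(g)$. The degree is a homotopy invariant, and it is additive under products and direct sums. Given an exact sequence of trivial bundles
\[
0\lra\C^k\stackrel{\alpha}{\lra}\C^N\stackrel{q}{\lra}\C^l\lra0
\]
over $S^3$, choose a splitting $\sigma$ of $q$ and set $\delta(\alpha,q)=\deg(\alpha,\sigma)$. The splittings form a convex set, so $\delta$ is well defined, and it is constant in continuous families of exact sequences. It vanishes if the exact sequence extends over the ball. Replacing $\sigma$ by $\sigma g$ shows that
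\begin{equation}\label{eq:delta}
\delta(\alpha,g^{-1}q)=\delta(\alpha,q)+\deg g\qquad\text{for }g:S^3\to\GL_l .
\end{equation}

\begin{lemma}\label{lem:degree}
Let $0\to\cO^k\stackrel{\alpha}{\to}\cO^N\stackrel{q}{\to}\cO^l\to\cT_0\to0$ be exact near a closed ball in $\C^2$, with $\cT_0$ supported at the centre. Then $|\delta(\alpha,q)|=\length\cT_0$.
\end{lemma}

\begin{proof}
We may shrink the ball. Then $\delta$ is unchanged by holomorphic changes of basis and by adding a trivial complex $\cO\stackrel{1}{\to}\cO$. Any free resolution over the local ring is the sum of the minimal one and trivial complexes, so $\delta$ depends only on $\cT_0$.

An extension of two modules has a resolution whose differentials are block triangular, with resolutions of the two modules on the diagonal. Scaling the off-diagonal blocks to zero is a homotopy through exact sequences on $S^3$. Thus $\delta$ is additive, and $\delta(\cT_0)=\length(\cT_0)\cdot\delta(\C)$. For the Koszul resolution of $\C$, the map
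\[
(\alpha,\sigma)=\begin{pmatrix}-z_2&\bar z_1\\ z_1&\bar z_2\end{pmatrix}
\]
is, up to a constant matrix, a diffeomorphism from the unit sphere to $\SU(2)$. So $\delta(\C)=\pm1$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:limit}]
Let $Z$ be a codimension two component of $S'=S(x)\cup\supp\cT$, with multiplicities $m_Z\geq 0$ in $\cC$ and $\ell_Z\geq 0$ in $\cC_\cT$. The sheaves $\cE$ and $\cK=\ker q$ are reflexive, hence locally free in codimension two. So a general point $z\in Z$ has a closed coordinate neighbourhood $U=B\times D$, with $B\subset\C^2$ a ball and $D\subset\C^{n-2}$ a polydisc, such that
\begin{itemize}
\item $S'\cap U=\{0\}\times D$, and $\cH$, $\cE$ and $\cK$ are free on $U$;
\item $\cT$ is flat over $D$, with fibres of length $\ell_Z$.
\end{itemize}
Trivialise $\cH$ and $\cE$ holomorphically and $E$ smoothly over $U$. For large $i$, the $g_i$ become $\GL_r$-valued maps on the shell $(B\setminus\frac12B^\circ)\times D$. We compute their degree on the sphere $\partial B\times\{0\}$ in two ways.

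\medskip\noindent{\bf Step 1.} The universal kernel on $X\times\Quot(\cH,\tau)$ is flat over the second factor, so it is locally free near $(z,q)$. Shrinking $U$ and choosing a frame, we obtain matrices $\alpha_i\to\alpha$ on $U$ whose columns are frames of $\ker q_i$ and of $\cK$. The sequence $(\alpha_i,q_i)$ is an exact sequence of bundles on all of $U$, so $\delta(\alpha_i,q_i)=0$. On the sphere, $(\alpha_i,g_i^{-1}q_i)\to(\alpha,q)$. By \eqref{eq:delta}, it follows that $\deg g_i=\delta(\alpha,q)$ for large $i$. Flatness implies that $(\alpha,q)$ restricts on $B\times\{0\}$ to a resolution of a module of length $\ell_Z$. Lemma \ref{lem:degree} now gives $|\deg g_i|=\ell_Z$ for large $i$.

\medskip\noindent{\bf Step 2.} Put $\cs(A)=-\frac1{8\pi^2}\tr(A\wedge dA+\frac23A^3)$. Then $d\cs(A)=\ch_2(A)$, and $\cs(g^*A)-\cs(A)-\beta(g)$ is exact. Let $\chi$ be a radial cutoff function on $B$ that equals $1$ near $\frac12B$. Let $\psi$ be a compactly supported top form on $D$ with integral $1$. The form $d\chi\wedge\psi$ is closed and compactly supported in the shell, where $g_i^*A_i\to A_x$ smoothly. Since $A_x$ is smooth on $U$, Stokes' theorem gives
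\begin{align*}
\int_U\bigl(\ch_2(A_i)-\ch_2(A_x)\bigr)\wedge\chi\psi
&=-\int_U d\chi\wedge\bigl(\cs(A_i)-\cs(A_x)\bigr)\wedge\psi\\
&=\int_U d\chi\wedge\beta(g_i)\wedge\psi+o(1)=-\deg g_i+o(1).
\end{align*}
The left hand side tends to $-m_Z$ by Definition \ref{def:conv}(1). So $\deg g_i\to m_Z$, and $m_Z=\ell_Z$ by Step 1.
\end{proof}

\section{The theta polynomial}\label{sec:theta}

\subsection{Complete intersection curves}
For positive integers $d_1,\dots,d_{n-1}$ let $T=\bigoplus_jH^0(\cO(d_j))$. We write $C_f\subset X$ for the zero scheme of $f\in T$.

\begin{lemma}\label{lem:curves}
The $d_j$ can be chosen with the following property. Let $\cF,\cF'\in\cZ$, with Jordan-H\"older filtrations, and put $\cE=(\Gr\cF)\dd$ and $\cE'=(\Gr\cF')\dd$. Then there is a smooth connected curve $C=C_f$, disjoint from the singular sets of $\Gr\cF$ and $\Gr\cF'$, such that
\begin{enumerate}
\item $\cF|_C$ and $\cF'|_C$ are semistable, with graded objects $\cE|_C$ and $\cE'|_C$;
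\item if $\cE|_C\cong\cE'|_C$, then $\cE\cong\cE'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ranks and discriminants of members of $\cB$ take finitely many values. A general hypersurface section preserves torsion freeness, and it multiplies the discriminant by its degree. So we can apply Theorem \ref{thm:langer} repeatedly, with $d_1\ll\dots\ll d_{n-1}$ depending only on $\cB$, and choose $f_1,\dots,f_{n-1}$ successively general. The resulting curve avoids the singular sets, and all Jordan-H\"older quotients of $\cF$ and $\cF'$ stay stable on it. This proves (1).

The reflexive sheaves $\cM=\mathcal Hom(\cE,\cE')$ form a bounded family. Dualising a presentation of $\cM^\vee$ gives an exact sequence
\[
0\lra\cM\lra\cO(k)^{\oplus v}\lra\cO(k')^{\oplus v'}
\]
with $k$ and $k'$ independent of $\cM$. It stays exact on $C$, near which $\cM$ is locally free. Take all $d_j>\max(k,k')$. By the Koszul resolution of $\cO_C$ and Kodaira vanishing, restriction to $C$ is then bijective on sections of $\cO(k)$ and $\cO(k')$, and hence on sections of $\cM$. So an isomorphism $\cE|_C\to\cE'|_C$ extends to a map $\cE\to\cE'$. Its determinant is a nonzero endomorphism of $\cJ$, that is, a nonzero constant. By reflexivity the map is an isomorphism.
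\end{proof}

Fix such $d_j$, and let $P(k)=\chi(\cF|_C(k))$, which depends only on $E$ and the $d_j$. Choose $a,b,s,t$ as in Theorem \ref{thm:ACK}, with $a$ so large that $P(a)>0$ and
\begin{equation}\label{eq:vanish}
H^i(\cG(k-d_J))=0\qquad\text{for } i>0,\ k\ge a,\ \cG\in\cB,\ J\subset\{1,\dots,n-1\}.
\end{equation}
Here $d_J=\sum_{j\in J}d_j$. Put $W=\Hom(\cO(a)^{\oplus s},\cO(b)^{\oplus t})$ and $\kappa=s-t$. Since $P(b)>P(a)$, we have $\kappa>0$.

\subsection{Chow forms}
Consider the incidence variety $I=\{(p,f)\in X\times T\mid p\in C_f\}$, with its projections $\rho:I\to X$ and $\varpi:I\to T$. The first is a vector bundle, the second is proper and surjective, and $\dim I=\dim T+1$. For a coherent sheaf $\cG$ on $X$, set
\[
\cV_k(\cG)=\varpi_*\rho^*\cG(k).
\]
The \emph{Chow form} $R_\cC\in\C[T]$ of an effective codimension two cycle $\cC$ is an equation of the divisor $\varpi_*\rho^*\cC$.

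\begin{lemma}\label{lem:chow}
The polynomial $R_\cC$ determines $\cC$. If $\cT$ is supported in codimension at least two, then $\cV_k(\cT)$ is a torsion sheaf whose divisor is that of $R_{\cC_\cT}$, for every $k$.
\end{lemma}

\begin{proof}
Let $Z\ne Z'$ be irreducible of codimension two, and pick $z\in Z\setminus Z'$. A general $C_f$ through $z$ meets $Z$ in a finite set and misses $Z'$. Hence $\varpi_*\rho^*Z$ is a positive multiple of a prime divisor, and different $Z$ give different prime divisors. This proves the first claim.

The support of $\rho^*\cT(k)$ has dimension at most $\dim T-1$, and its cycle in that dimension is $\rho^*\cC_\cT$. The support is finite over the generic point of any divisor in $T$. Comparing lengths there proves the second claim.
\end{proof}

\subsection{Definition and factorisation}
Let $\cG$ be a direct sum of members of $\cB$, and let $k\in\{a,b\}$. Locally on $X$, the equations of $I$ are linear coordinates on $T$. So their Koszul complex, tensored with $\cG$, resolves $\rho^*\cG$. By \eqref{eq:vanish}, $R\varpi_*\rho^*\cG(k)$ is represented by the complex of free modules
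\begin{equation}\label{eq:koszul}
\cdots\lra\bigoplus_jH^0(\cG(k-d_j))\otimes\cO_T\lra H^0(\cG(k))\otimes\cO_T ,
\end{equation}
whose last term is in degree zero. Consequently the higher direct images vanish, and \eqref{eq:koszul} is a resolution of $\cV_k(\cG)$.

The sheaf $\cV_k(\cG)$ is torsion free, because $\rho^*\cG$ is torsion free and $\varpi$ is dominant. Suppose that $C_f$ is a curve disjoint from $\sing\cG$. Then the fibre of \eqref{eq:koszul} at $f$ computes the cohomology of $\cG|_{C_f}(k)$, so this cohomology lies in degree zero. Hence $\cV_k(\cG)$ is locally free at $f$, with fibre $H^0(\cG|_{C_f}(k))$. As $\cG$ has the slope of $E$, Riemann-Roch shows that the rank of $\cV_k(\cG)$ is $P(k)\rank\cG/r$.

A torsion free sheaf on an affine space is locally free outside codimension two, and its determinant has a trivialisation that is unique up to a constant. A map between two such sheaves of equal rank therefore has a determinant, which is a polynomial defined up to a nonzero constant. Determinants are multiplicative in compositions and in short exact sequences. The determinant of an injective map is an equation for the divisor of its cokernel.

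\begin{defi}
The \emph{theta polynomial} $\theta_\cG\in\C[T\times W]$ is the determinant of the tautological map
\[
\phi:\cV_a(\cG)^{\oplus s}\lra\cV_b(\cG)^{\oplus t},
\]
where both sheaves are pulled back to $T\times W$.
\end{defi}

\begin{prop}\label{prop:theta}
Let $\cF,\cF'\in\cZ$, and write $\gamma(\cF)=(\cE,\cC)$. Then
\begin{enumerate}
\item $\theta_\cF\doteq\theta_\cE\cdot R_\cC^{\,\kappa}$, and this polynomial is nonzero;
\item $\theta_\cF\doteq\theta_{\cF'}$ if and only if $\gamma(\cF)=\gamma(\cF')$.
\end{enumerate}
\end{prop}

\begin{proof}
Since the higher direct images vanish, $\cV_k$ preserves the exactness of the sequences $0\to\cF_{j-1}\to\cF_j\to\cG_j\to0$. Hence $\theta_\cF\doteq\prod_j\theta_{\cG_j}\doteq\theta_{\Gr\cF}$. For the same reason, the sequence
\[
0\lra\cV_k(\Gr\cF)\stackrel{\iota_k}{\lra}\cV_k(\cE)\lra\cV_k(\cE/\Gr\cF)\lra0
\]
is exact. Lemma \ref{lem:chow} gives $\det\iota_a\doteq\det\iota_b\doteq R_\cC$. Taking determinants in $\phi\circ\iota_a^{\oplus s}=\iota_b^{\oplus t}\circ\phi$, we find
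\[
\theta_\cE\cdot R_\cC^{\,s}\doteq R_\cC^{\,t}\cdot\theta_{\Gr\cF}.
\]
This is the formula in (1), and it implies the ``if'' part of (2).

Write $\gamma(\cF')=(\cE',\cC')$ and choose $C=C_f$ by Lemma \ref{lem:curves}. The description of the fibres of $\cV_k$ shows that
\[
\theta_\cF(f,\cdot)\doteq\vartheta_{\cF|_C},\qquad\theta_{\cF'}(f,\cdot)\doteq\vartheta_{\cF'|_C}.
\]
These are nonzero by Theorem \ref{thm:ACK}, which completes (1). If $\theta_\cF\doteq\theta_{\cF'}$, the same theorem shows that $\cF|_C$ and $\cF'|_C$ are S-equivalent. So $\cE\cong\cE'$ by Lemma \ref{lem:curves}. Cancelling $\theta_\cE$ in (1) gives $R_\cC\doteq R_{\cC'}$, and $\cC=\cC'$ by Lemma \ref{lem:chow}.
\end{proof}

\subsection{Theta polynomials in families}

\begin{prop}\label{prop:Theta}
There is a finite morphism $\Theta:\Mss\to\PP$ to a projective space such that $\Theta([\cF])=\Theta([\cF'])$ if and only if $\gamma(\cF)=\gamma(\cF')$.
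\end{prop}

\begin{proof}
By \eqref{eq:vanish}, the sheaves $p_{\cZ*}\mathscr U(k-d_J)$ are locally free and commute with base change. So for $k=a,b$ the complexes \eqref{eq:koszul} fit together into complexes of vector bundles on $\cZ\times T$. Let $\Omega$ be the open set where the fibres of both complexes are exact in negative degrees. Over $\Omega$ the complexes resolve vector bundles $\mathscr V_a$ and $\mathscr V_b$. The determinant of $\phi:\mathscr V_a^{\oplus s}\to\mathscr V_b^{\oplus t}$ is an $\SL(V)$-invariant section, over $\Omega\times W$, of the pullback of $\lambda(w)$, where
\[
w=\bigl(t[\cO(b)]-s[\cO(a)]\bigr)\prod\nolimits_j\bigl(1-[\cO(-d_j)]\bigr)\in K(X).
\]

The slice of $\Omega$ over $\cF\in\cZ$ is the locus where the torsion free sheaves $\cV_a(\cF)$ and $\cV_b(\cF)$ are locally free. So the complement of $\Omega\times W$ has codimension at least two in every fibre of the smooth projection $\cZ\times T\times W\to\cZ$. The structure sheaf therefore has depth at least two along it \cite[Thm.\ 23.3]{Mat}, and the section extends. We obtain
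\[
\theta\in H^0(\cZ,\lambda(w))^{\SL(V)}\otimes\C[T\times W],
\]
whose value at each $\cF$ is a nonzero multiple of $\theta_\cF$.

Next we identify $\lambda(w)$. Put $k_0=\kappa\, d_1\cdots d_{n-1}>0$. Since $[\cO(k)]=(1-\eta)^{-k}$ and $\eta^{n+1}=0$, the class $w+k_0\eta^{n-1}$ is an integer multiple of $\eta^n$. Hence $rw-k_0u$ is an integer combination of classes of points. Its coefficients sum to zero, because $\chi(E\cdot w)=tP(b)-sP(a)=0$ and $\chi(E\cdot u)=0$. As $\cZ$ is reduced and the determinant is fixed, the see-saw principle shows that $\lambda([\cO_p])=\det\mathscr U|_{\{p\}\times\cZ}$ is independent of $p\in X$. Therefore $\lambda(w)^r\cong\mathscr L^{k_0}$. This isomorphism is equivariant, since $\SL(V)$-linearisations on a reduced scheme are unique \cite[Prop.\ 1.4]{GIT}.

The finitely many coefficients of $\theta^{rN}$ thus descend to sections of the ample line bundle $\cO_{\Mss}(k_0)$. They have no common zero, by Proposition \ref{prop:theta}(1) and the surjectivity of $\pi$. They define a morphism $\Theta$ with $\Theta([\cF])=[\theta_\cF^{rN}]$. It is finite because $\Theta^*\cO_\PP(1)$ is ample, and its fibres are given by Proposition \ref{prop:theta}(2).
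\end{proof}

\section{A complex structure on $\Mbar$}\label{sec:complex}

\subsection{The topology}
Let $Y=\Theta(\Mmu)$. This is a projective variety, and it is the closure of $\Theta(M^s)$ in the analytic topology. By Proposition \ref{prop:limit}, every $x\in\Mbar$ equals $\gamma(\cF)$ for some $\cF\in\cZ$. By Proposition \ref{prop:Theta}, the rule $\Psi(x)=\Theta([\cF])$ gives a well defined injection $\Psi:\Mbar\to\PP$.

\begin{prop}\label{prop:homeo}
The map $\Psi$ is a bijection onto $Y$. For $x_i,x\in\Mbar$, we have $x_i\to x$ if and only if $\Psi(x_i)\to\Psi(x)$. In particular, $\Psi$ is a homeomorphism.
\end{prop}

\begin{proof}
We first treat sequences $A_i\in\Mst$. If $A_i\to x$, Proposition \ref{prop:limit} applies to every subsequence, and the continuity of $\Theta\circ\pi$ gives $\Psi(A_i)\to\Psi(x)$. Every sequence in $\Mst$ has a convergent subsequence, so it follows that the image of $\Psi$ is $Y$.

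Now fix $x\in\Mbar$. Take a compact $K\subset X\setminus S(x)$, an integer $j\ge1$, a smooth $(2n-4)$-form $\varphi$ and $\varepsilon>0$. Let $\cU(K,j,\varphi,\varepsilon)$ be the set of $y\in\Mbar$ such that
\[
S(y)\cap K=\emptyset,\qquad|\langle c(y)-c(x),\varphi\rangle|<\varepsilon,\qquad\|g^*A_y-A_x\|_{C^j(K)}<\varepsilon
\]
for some isometry $g$ over $K$. A sequence converges to $x$ if and only if it eventually lies in each of these sets. We claim that each $\cU=\cU(K,j,\varphi,\varepsilon)$ contains $\Psi^{-1}(O)$ for some open neighbourhood $O$ of $\Psi(x)$.

Choose a compact $K'\subset X\setminus S(x)$ containing $K$ in its interior, and let $\cU'=\cU(K',j,\varphi,\varepsilon/2)$. There is an open $O\ni\Psi(x)$ with $\Mst\cap\Psi^{-1}(O)\subset\cU'$. Otherwise we could find $A_i\in\Mst\setminus\cU'$ with $\Psi(A_i)\to\Psi(x)$. A subsequence would converge to some $x'$ with $\Psi(x')=\Psi(x)$, that is, to $x$, which is impossible.

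Let $y\in\Psi^{-1}(O)$, and write $y=\lim A_i$ with $A_i\in\Mst$. Then $\Psi(A_i)\to\Psi(y)$, so $A_i\in\cU'$ for large $i$. We check the three conditions defining $\cU$.
\begin{itemize}
\item The curvatures of the $A_i$ are uniformly bounded on $K'$, so $S(y)\cap K=\emptyset$ by Lemma \ref{lem:limits}.
\item The bound on $c(A_i)-c(x)$ passes to the limit.
\item There are isometries over $K$ with $\|g_i^*A_i-A_x\|_{C^j}<\varepsilon/2$ and $\tilde g_i^*A_i\to A_y$. By \eqref{eq:boot}, the $v_i=\tilde g_i^{-1}g_i$ are bounded in $C^{j+1}(K)$. So $v_i^*A_y-g_i^*A_i=v_i^{-1}(A_y-\tilde g_i^*A_i)v_i$ tends to zero in $C^j(K)$, and $g=v_i$ serves for large $i$.
\end{itemize}
Thus $y\in\cU$, which proves the claim.

The claim shows that $\Psi(x_i)\to\Psi(x)$ implies $x_i\to x$. Conversely, suppose that $x_i\to x$. Since $Y$ is compact, it suffices to show that any limit $\Psi(y)$ of a subsequence of $\Psi(x_i)$ equals $\Psi(x)$. Along that subsequence $x_i\to y$, so $y=x$ by uniqueness of limits.
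\end{proof}

\subsection{The structure sheaf}

\begin{proof}[Proof of Theorems \ref{thm:I} and \ref{thm:II}]
By Proposition \ref{prop:homeo}, $\Mbar$ is compact and metrisable, and $\overline\Phi=\Psi^{-1}\circ\Theta:\Mmu\to\Mbar$ is a continuous surjection. If $\overline\Phi([\cF])=\gamma(\cF')$, then $\Theta([\cF])=\Theta([\cF'])$, and so $\gamma(\cF)=\gamma(\cF')$. Thus $\overline\Phi([\cF])=\gamma(\cF)$. In particular, $\overline\Phi$ extends $\Phi$.

From now on $\Theta$ denotes the finite surjection $\Mmu\to Y$. Let $Q=(\Mmu\times_Y\Mmu)_{red}$, with projections $p_1,p_2$ and structure map $\Theta_Q:Q\to Y$. Then
\[
\cA=\ker\bigl(p_1^*-p_2^*:\Theta_*\cO_{\Mmu}\lra\Theta_{Q*}\cO_Q\bigr)
\]
is a coherent sheaf of reduced $\cO_Y$-algebras. So $Y'=\operatorname{Spec}_Y\cA$ is finite over $Y$, and hence is a projective variety. The inclusion $\cA\subset\Theta_*\cO_{\Mmu}$ gives a finite surjection $\Mmu\to Y'$. This map is constant on the fibres of $\Theta$, because its compositions with $p_1$ and $p_2$ agree. Therefore $Y'\to Y$ is bijective, and it is a homeomorphism in the analytic topology.

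Use $\Psi$ to identify $\Mbar$ with $Y'$. Analytification is exact and commutes with finite direct images. So the sections of $\cA^{an}$ are the holomorphic functions upstairs that are constant on the fibres of $\overline\Phi$. This is the structure sheaf described in Theorem \ref{thm:II}. We have proved (1) and, in view of Section \ref{sec:GT}, also (2).

Suppose that $\gamma(\cF)=(\cE,0)$ with $\cE\in M^s$. Then $(\Gr\cF)\dd$ is stable, so $\cF=\Gr\cF\subset\cE$. The Hilbert polynomials agree, and hence $\cF=\cE$. Thus every point of $(M^s)^{wn}$ is a whole fibre of $\Theta$. Consequently $Y_0=\Theta(M^s)$ is the complement of the closed set $\Theta(\Mmu\setminus M^s)$, and over $Y_0$ the variety $Q$ is the diagonal. There $\cA=\Theta_*\cO_{\Mmu}$, so $\overline\Phi$ maps $(M^s)^{wn}$ isomorphically onto a Zariski open subset of $Y'$. This subset is $\Mst$, and it is dense by the definition of $\Mbar$. This proves (3) and completes the proof of Theorem \ref{thm:I}.
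\end{proof}

\end{document}
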